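\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.2in]{geometry}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Flip}{\textsc{Flip}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}{Question}

\begin{document}

\title[Counting and sampling for random 2-SAT]{Counting and sampling solutions of random 2-SAT\\ up to the satisfiability threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a deterministic fully polynomial-time approximation scheme for the number of solutions of a random 2-CNF formula at every fixed clause density below the satisfiability threshold, together with a polynomial-time algorithm that samples an almost uniform solution. The counting algorithm is correct on every input, and only its running time depends on the formula being random. Both results follow from a theorem about formulas with random signs on an arbitrary graph whose self-avoiding walks grow at a rate less than $2$. We prove this theorem by propagating intervals through the tree of self-avoiding walks and showing that each clause at least halves the expected length of an interval, no matter how many cycles the graph has. The argument allows arbitrary weights on the variables, and so it also computes the least number of true variables in a solution.
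\end{abstract}

\maketitle

\section{Introduction}

Let $\Phi=\Phi(n,m)$ be a random 2-CNF formula: the conjunction of $m\ge1$ clauses drawn independently and uniformly from the $4\binom n2$ clauses on two distinct variables out of $n$. We call $\alpha=m/n$ the \emph{density} of $\Phi$ and write $Z(\Phi)$ for its number of satisfying assignments, or \emph{solutions}. Chv\'atal and Reed~\cite{CR} and Goerdt~\cite{Goerdt} proved that, with probability tending to $1$, the formula is satisfiable if $\alpha<1$ is fixed and unsatisfiable if $\alpha>1$ is fixed.

Three algorithmic tasks are associated with a random constraint satisfaction problem: to find a solution, to count the solutions, and to sample one uniformly. For 2-SAT the first takes linear time on every input~\cite{APT}. The other two are hard in the worst case. Exact counting is \#P-complete~\cite{Valiant}, and unless $\mathrm{NP}=\mathrm{RP}$ there is no efficient approximation, even for monotone formulas in which each variable occurs at most six times~\cite{Sly}. This raises the question of whether the solutions of a \emph{random} 2-CNF formula can be counted, to within a factor $1+\eps$ and in time polynomial in $n$ and $1/\eps$, throughout the satisfiable regime.

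For $\alpha<1/2$ this is easy, since the formula typically splits into components of logarithmic size. Above $1/2$ there is a giant component with linearly many independent cycles. Montanari and Shah~\cite{MS} gave an algorithm for $\alpha<0.58\ldots$ that estimates the logarithm of a softened version of $Z(\Phi)$ to within $o(n)$. Achlioptas, Coja-Oghlan, Hahn-Klimroth, Lee, M\"uller, Penschuck, and Zhou~\cite{ACHLMPZ} determined the limit of $\frac1n\log Z(\Phi)$ for all $\alpha<1$, confirming a prediction of Monasson and Zecchina~\cite{MZ}. They also showed that Belief Propagation approximates most marginals up to a small additive error. These results locate the number of solutions up to a factor $e^{o(n)}$. Since $\log Z(\Phi)$ has Gaussian fluctuations of order $\sqrt n$~\cite{CCMRRZZ}, a $(1+\eps)$-approximation requires much finer information about the particular formula.

Approximation schemes are known for random $k$-SAT when $k$ is large. The first is due to Galanis, Goldberg, Guo, and Yang~\cite{GGGY}. After improvements such as~\cite{HWY}, Chen, Lonkar, Wang, Yang, and Yin~\cite{CLWYY} came within a factor $\operatorname{poly}(k)$ of the satisfiability threshold. These arguments use the Lov\'asz Local Lemma and need long clauses. For $k=2$ we know of no earlier approximation scheme, deterministic or randomized, at any density in $(1/2,1)$.

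We answer the question at every fixed density below the threshold.

\begin{theorem}\label{thmMain}
There is an absolute constant $C$ for which the following holds. There is a deterministic algorithm that, given any 2-CNF formula and $\eps\in(0,1)$, outputs a number $\widehat Z$ with
\[ Z\le \widehat Z\le(1+\eps)Z\,, \]
where $Z$ is the number of solutions. If $\alpha=m/n<1$, then with probability at least $1-1/n$ over $\Phi(n,m)$, for all $\eps\in(0,1)$ simultaneously:
\begin{enumerate}
\item this algorithm runs in time $(n/\eps)^{C/(1-\alpha)}$;
\item a randomized algorithm with the same running time either correctly reports that $\Phi$ is unsatisfiable, or outputs a solution whose law is within total variation distance $\eps$ of uniform.
\end{enumerate}
\end{theorem}

The counting algorithm begins with a satisfiability test, so with high probability it also runs in polynomial time for fixed $\alpha>1$. The only fixed density that we do not cover is $\alpha=1$.

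\subsection{Weighted connective constants and approximation algorithms}

Theorem~\ref{thmMain} uses little of the randomness in $\Phi$. We need the signs of the literals to be random, but the graph of the formula enters only through a count of its self-avoiding walks. We now state the result in this generality, allowing weights on the variables and soft clauses.

Let $G=(V,E)$ be a loopless multigraph with $n$ vertices and $m$ edges. A \emph{weighted formula} $F$ on $G$ consists of
\begin{itemize}
\item an \emph{activity} $\lambda_x>0$ for each $x\in V$;
\item a \emph{penalty} $b_e\in[0,1)$ for each $e\in E$;
\item two \emph{signs} $s_{e,x},s_{e,y}\in\{\pm1\}$ for each edge $e$ with ends $x$ and $y$.
\end{itemize}
An assignment $\sigma\in\{\pm1\}^V$ \emph{violates} $e$ if $\sigma_x\ne s_{e,x}$ and $\sigma_y\ne s_{e,y}$. We put
\[ \wt_F(\sigma)=\prod_{x:\,\sigma_x=+1}\lambda_x\prod_{e\text{ violated by }\sigma}b_e\,,\qquad Z(F)=\sum_{\sigma}\wt_F(\sigma)\,. \]
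When $Z(F)>0$, the \emph{Gibbs measure} of $F$ is $\mu_F=\wt_F/Z(F)$. An ordinary 2-CNF formula has $\lambda_x=1$ and $b_e=0$ throughout. We say that $F$ has \emph{random signs} if $G$, the activities, and the penalties are fixed, while the $2m$ signs are independent and uniform.

For the algorithms we take all parameters to be rational. The \emph{size} of $F$ is the least integer $B\ge n+m+1$ such that the product of the numerators and denominators of all activities and all nonzero penalties is at most $2^B$.

A \emph{walk} of length $k$ will always mean a self-avoiding walk: a sequence
\[ \gamma=(x_0,e_1,x_1,\dots,e_k,x_k) \]
in which the vertices are distinct and $e_i$ joins $x_{i-1}$ to $x_i$. We write $|\gamma|=k$.

\begin{defn}
The weight of an edge and the weight of a walk are
\begin{equation}\label{eqWeight}
w_e=\frac12\cdot\frac{1-b_e}{1+b_e}\,,\qquad w(\gamma)=\prod_{i=1}^{|\gamma|}w_{e_i}\,.
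\end{equation}
Let $N_k$ be the number of walks of length $k$ in $G$, with any starting vertex, and let $S_k$ be their total weight. For $A\ge1$, $\rho>0$ and $D\ge2$, we call $F$ \emph{$(A,\rho,D)$-sparse} if
\[ S_k\le A\rho^k\quad\text{and}\quad N_k\le AD^k\qquad\text{for all }k\ge0\,. \]
\end{defn}

Sparsity does not depend on the signs or the activities. In applications $A$ is polynomial in $n$, so that $D$ bounds the connective constant of the graph and $\rho$ bounds its \emph{weighted connective constant}. For ordinary formulas $S_k=2^{-k}N_k$.

\begin{theorem}\label{thmGeneral}
There is a deterministic algorithm that, given any weighted formula $F$ and $\eps\in(0,1)$, outputs $\widehat Z$ with $Z(F)\le\widehat Z\le(1+\eps)Z(F)$. Suppose that $F$ has size $B$, has random signs, and is $(A,\rho,D)$-sparse with $\rho<1$. Let $\delta\in(0,1)$. Then with probability at least $1-\delta$ over the signs, for all $\eps\in(0,1)$ simultaneously:
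\begin{enumerate}
\item this algorithm runs in time
\begin{equation}\label{eqTime}
\left(\frac{AB}{\eps\delta}\right)^{O(\log D/(1-\rho))}\,,
\end{equation}
with an absolute implied constant;
\item if $Z(F)>0$, a randomized algorithm that is given $F,\eps,A,\rho,\delta$ outputs in time~\eqref{eqTime} an assignment of positive weight whose law is within total variation distance $\eps$ of $\mu_F$.
\end{enumerate}
\end{theorem}

\subsubsection{Examples: optimization and soft clauses}

The activities in Theorem~\ref{thmGeneral} may be exponentially small, and this turns counting into optimization. Finding a solution of a 2-CNF formula with the fewest true variables is NP-hard, since it contains the vertex cover problem. On random formulas it is tractable up to the threshold.

\begin{cor}\label{corOpt}
Let $\alpha=m/n<1$. With probability at least $1-1/n$ over $\Phi(n,m)$, if $\Phi$ is satisfiable then the least number of true variables in a solution can be computed deterministically in time $n^{O(1/(1-\alpha))}$. A randomized algorithm with the same running time finds an optimal solution with probability at least $1/2$.
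\end{cor}

With soft clauses the theorem also applies at densities above the threshold.

\begin{cor}\label{corSoft}
Fix $\alpha>0$ and a rational $b=e^{-\beta}\in(0,1)$ with $\alpha\tanh(\beta/2)<1$. Give each clause of $\Phi(n,m)$ the penalty $b$, where $m\le\alpha n$. Then with probability at least $1-1/n$ the counting and sampling algorithms of Theorem~\ref{thmGeneral} succeed in time polynomial in $n$ and $1/\eps$.
\end{cor}

In Section~\ref{secConstant} we also treat formulas in which some variables occur more often than others.

\subsection{The influence of a variable}

The sampler is built from a procedure that changes the value of one variable and then repairs the rest of the assignment. Its analysis shows that a variable has bounded total influence on average.

For a variable $x$ of $\Phi$, let $W_x$ be the least expected Hamming distance in a coupling of a uniform solution with $x$ true and a uniform solution with $x$ false. Set $W_x=0$ unless solutions of both kinds exist.

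\begin{theorem}\label{thmInfluence}
If $\alpha=m/n<1$, then $\E W_x\le 1/(1-\alpha)$ for every variable $x$.
\end{theorem}

\subsection{Methods}

We compute marginals on the self-avoiding walk tree of Weitz~\cite{Weitz}. Sinclair, Srivastava, \v{S}tefankovi\v{c}, and Yin~\cite{SSSY} bounded the error from truncating this tree in terms of the connective constant; see~\cite{LY} for a recent treatment of multi-spin systems. Michelen and Perkins~\cite{MP} weighted each step of a walk by the strength of the interaction in order to prove uniqueness for repulsive point processes, and $S_k$ is a weighted sum of this kind.

If the signs are chosen adversarially, a clause with penalty $b$ can transmit an error in log-odds with a factor as large as $(1-\sqrt b)/(1+\sqrt b)$. For hard clauses this factor is $1$, and a worst-case estimate of it reaches only the easy range $\alpha<1/2$. The factors for the two possible signs of a literal, however, add up to at most $1$. Achlioptas et al.\ \cite{ACHLMPZ} averaged over signs in this way on the Galton--Watson tree, where distinct branches are independent.

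For a $(1+\eps)$-approximation we must follow walks for a large multiple of $\log n$ steps. At that depth the formula is far from a tree, a clause may appear in polynomially many branches, and the branches are dependent. We therefore use only a weaker independence, which holds exactly on every graph: the subtree below a walk does not involve the signs of the clauses on that walk. We measure errors by lengths of intervals, which add over branches, so this is all the independence we need. Gamarnik, Goldberg, and Weber~\cite{GGW} similarly averaged over fresh randomness along a computation tree in their work on optimization with random costs.

Hard clauses produce infinite log-odds and contradictory boundary conditions. We avoid both by replacing the penalty $0$ with an exponentially small one. The log-odds are then only polynomially large, while the contraction rate remains at most $1/2$ per clause.

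Sampling does not follow from counting by the usual self-reduction, because the values already sampled are correlated with the remaining signs. We instead release the variables from a fixed assignment one at a time and repair the sample after each release. Efthymiou~\cite{Efthymiou} used successive local repairs to sample colorings of random graphs. Our repair step is an algorithmic form of the recursive coupling along the self-avoiding walk tree; see Chen and Feng~\cite{CF}, and Chen, Liu, and Vigoda~\cite{CLV} for the corresponding product formula for influences. Apart from the satisfiability test of~\cite{APT}, the proofs below are self-contained.

\section{The weighted connective constant}\label{secConstant}

In this section we bound the number of walks in random formulas and deduce Theorem~\ref{thmMain} and the two corollaries from Theorem~\ref{thmGeneral}.

\subsection{Uniform random formulas}

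The formula $\Phi(n,m)$ can be generated in two stages. First choose $m$ independent uniform pairs of variables, which form a multigraph $G$. Then choose the signs. Conditionally on $G$, the formula has random signs.

\begin{lemma}\label{lemWalks}
Let $\alpha=m/n$. The expected number of walks of length $k$ from a given vertex of $G$ is at most $(2\alpha)^k$. With probability at least $1-1/(2n)$ we have $N_k\le2n^3(2\alpha)^k$ for all $k\ge0$.
\end{lemma}

\begin{proof}
There are at most $(n-1)^k$ choices for $x_1,\dots,x_k$, and at most $m^k$ choices of distinct clauses to serve as $e_1,\dots,e_k$. These clauses lie on the required pairs with probability $\binom n2^{-k}$. The product of the three quantities is $(2\alpha)^k$. Hence $\E N_k\le n(2\alpha)^k$, and by Markov's inequality the bound on $N_k$ fails with probability at most $1/(2n^2)$. Since $N_k=0$ for $k\ge n$, a union bound finishes the proof.
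\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmMain}]
An arbitrary 2-CNF formula can be reduced by unit propagation to one in which every clause has two distinct variables, so the algorithm of Theorem~\ref{thmGeneral} applies to it. On the event of Lemma~\ref{lemWalks}, the formula $\Phi$ is $(2n^3,\alpha,2)$-sparse, and its size is at most $2n$. Apply Theorem~\ref{thmGeneral} conditionally on $G$, with $\delta=1/(2n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corOpt}]
Give every variable the activity $t=2^{-n-2}$. The resulting weighted formula has size $O(n^2)$ and the same sparsity as before, and we apply Theorem~\ref{thmGeneral} in the same way. If the least number of true variables is $k$, then $t^k\le Z\le2^nt^k$. With $\eps=1/4$ the output therefore lies in $[t^k,t^{k-1}/2]$. These intervals are disjoint for different $k$, so the output determines $k$.

The optimal solutions have Gibbs measure at least $1/(1+2^nt)=4/5$. The sampler thus returns one with probability at least $4/5-1/4>1/2$.
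\end{proof}

\begin{proof}[Proof of Corollary~\ref{corSoft}]
Every edge has weight $\frac12\tanh(\beta/2)$. On the event of Lemma~\ref{lemWalks} the formula is sparse with $A=2n^3$, $\rho=\alpha\tanh(\beta/2)$ and $D=\max\{2,2\alpha\}$. Again take $\delta=1/(2n)$.
\end{proof}

\subsection{Non-uniform random formulas}

Let $(p_x)_{x\in V}$ be a probability vector with $u=\sum_xp_x^2<1$. Suppose that each of the $m$ clauses independently chooses the pair $\{x,y\}$ with probability $2p_xp_y/(1-u)$ and receives uniform signs. Friedrich and Rothenberger~\cite{FR} showed that if $\max_xp_x^2=o(u)$, then this model has a sharp satisfiability threshold at $m=1/u$.

Our algorithms reach this threshold too. Put $\rho=mu/(1-u)$. For $k\ge1$,
\[ \E N_k\le\left(\frac{2m}{1-u}\right)^k\sum_{x_0,\dots,x_k}p_{x_0}\,p_{x_1}^2\cdots p_{x_{k-1}}^2\,p_{x_k}=\frac{(2\rho)^k}{u}\le n(2\rho)^k\,, \]
and $N_0=n$. The proofs above now give Theorem~\ref{thmMain} and Corollary~\ref{corOpt} for this model, with $\rho$ in place of $\alpha$. The hypothesis of~\cite{FR} implies $u\to0$, because $u\le\max_xp_x$, and so $\rho=(1+o(1))mu$.

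In both models the exponent in our running time diverges at the threshold, and we obtain no polynomial bound inside the scaling window $m=n+O(n^{2/3})$ of~\cite{BBCKW}.

\begin{question}
Is there an approximation scheme for $Z(\Phi(n,m))$ whose running time is, with high probability, bounded by a single polynomial in $n$ and $1/\eps$ for every sequence $m=m(n)$?
\end{question}

\section{Soft formulas, marginals, and recursions}\label{secPrelim}

In this section we remove the hard constraints and derive the one-step recursion for marginals. We abbreviate the values $\pm1$ to $\pm$.

\subsection{Soft formulas}

A weighted formula is \emph{soft} if all its penalties are positive.

\begin{lemma}\label{lemSoften}
Let $F$ have size $B$ and $Z(F)>0$, and let $\eps\in(0,1)$. Obtain $F'$ from $F$ by replacing every zero penalty with $b_*=\eps2^{-3B-2}$. Then
\[ Z(F)\le Z(F')\le(1+\eps/4)Z(F)\,, \]
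and $\mu_{F'}$ is within total variation distance $\eps/4$ of $\mu_F$. If $F$ is $(A,\rho,D)$-sparse then so is $F'$.
\end{lemma}

\begin{proof}
An assignment of positive weight in $F$ has weight at least $2^{-B}$, and it has the same weight in $F'$. The other assignments have total weight in $F'$ at most
\[ b_*\prod_x(1+\lambda_x)\le b_*2^{2B}\le\frac\eps4Z(F)\,. \]
This proves the bounds on $Z(F')$. The bound on the distance follows because $\mu_F$ is $\mu_{F'}$ conditioned on an event of probability $Z(F)/Z(F')\ge1-\eps/4$. Finally, $w_e$ is decreasing in $b_e$.
\end{proof}

For a soft formula $F$ and a variable $x$, the \emph{log-odds} of $x$ is the real number
\[ \theta(F,x)=\log\frac{\mu_F(\sigma_x=+)}{\mu_F(\sigma_x=-)}\,. \]
To each edge $e$ we associate the function
\begin{equation}\label{eqG}
g_e(t)=\log\frac{e^t+1}{e^t+b_e}\,.
\end{equation}
It decreases from $\log(1/b_e)$ to $0$, with
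\begin{equation}\label{eqGprime}
|g_e'(t)|=\frac{e^t}{e^t+b_e}-\frac{e^t}{e^t+1}\,.
\end{equation}

\subsection{A telescoping identity}

Fix an ordering of the edges that does not depend on the signs. Let $F$ be soft and let $x$ be a variable. Let $e_1<\dots<e_d$ be the edges at $x$, and let $y_1,\dots,y_d$ be their other ends, which need not be distinct. For an edge $e$ from $x$ to $y$ and $a,c\in\{\pm\}$, put
\[ \Psi_e(a,c)=\begin{cases}b_e&\text{if }a\ne s_{e,x}\text{ and }c\ne s_{e,y},\\ 1&\text{otherwise.}\end{cases} \]

Write $F-x$ for the formula obtained by deleting $x$ and its edges. For $0\le i\le d$, let $\nu_i$ be the probability measure on $\{\pm\}^{V\setminus\{x\}}$ given by
\begin{equation}\label{eqNu}
\nu_i(\sigma)=\frac1{Z_i}\wt_{F-x}(\sigma)\prod_{j\le i}\Psi_{e_j}(+,\sigma_{y_j})\prod_{j>i}\Psi_{e_j}(-,\sigma_{y_j})\,,
\end{equation}
where $Z_i$ is the normalizing constant. The first $i$ clauses at $x$ see the value $+$ and the rest see the value $-$. In particular, $\nu_d$ and $\nu_0$ are the laws of the other variables under $\mu_F$ given $\sigma_x=+$ and $\sigma_x=-$ respectively.

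For $1\le i\le d$, define a soft formula $F_{x,e_i}$ as follows. Start from $F-x$. For each $j\ne i$, multiply the activity of $y_j$ by $\Psi_{e_j}(a_j,+)/\Psi_{e_j}(a_j,-)$, where $a_j=+$ for $j<i$ and $a_j=-$ for $j>i$. The Gibbs measure of $F_{x,e_i}$ is proportional to the right-hand side of~\eqref{eqNu} with the factor for $e_i$ omitted. Hence
\begin{equation}\label{eqTilt}
\nu_i(\sigma)\propto\Psi_{e_i}(+,\sigma_{y_i})\,\mu_{F_{x,e_i}}(\sigma)\,,\qquad
\nu_{i-1}(\sigma)\propto\Psi_{e_i}(-,\sigma_{y_i})\,\mu_{F_{x,e_i}}(\sigma)\,.
\end{equation}
The next lemma is the recursion of Weitz~\cite{Weitz}, written for weighted formulas.

\begin{lemma}\label{lemRecursion}
With the notation above,
\[ \theta(F,x)=\log\lambda_x+\sum_{i=1}^ds_{e_i,x}\,g_{e_i}\big(s_{e_i,y_i}\,\theta(F_{x,e_i},y_i)\big)\,. \]
\end{lemma}

\begin{proof}
We have $e^{\theta(F,x)}=\lambda_xZ_d/Z_0=\lambda_x\prod_{i=1}^dZ_i/Z_{i-1}$. Fix $i$, write $e=e_i$ and $y=y_i$, and let $\langle\cdot\rangle$ denote expectation under $\mu_{F_{x,e}}$. Then
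\[ \frac{Z_i}{Z_{i-1}}=\frac{\langle\Psi_e(+,\sigma_y)\rangle}{\langle\Psi_e(-,\sigma_y)\rangle}\,. \]
Put $t=s_{e,y}\theta(F_{x,e},y)$, so that $\sigma_y=s_{e,y}$ with probability $e^t/(e^t+1)$. We obtain
\begin{equation}\label{eqNormalizer}
\langle\Psi_e(s_{e,x},\sigma_y)\rangle=1\,,\qquad\langle\Psi_e(-s_{e,x},\sigma_y)\rangle=\frac{e^t+b_e}{e^t+1}=e^{-g_e(t)}\,.
\end{equation}
Therefore $\log(Z_i/Z_{i-1})=s_{e,x}\,g_e(t)$.
\end{proof}

\section{Tree recursions}\label{secTrees}

In this section we iterate Lemma~\ref{lemRecursion} and truncate the resulting computation. Throughout, $F$ is a soft formula and all walks start at a fixed root $x_0$. The walk of length $0$ is also denoted by $x_0$.

\subsection{The formula at the end of a walk}

Suppose that $\gamma$ ends at $x$ and that the edge $e$ joins $x$ to a vertex $y$ not on $\gamma$. We then say that $e$ \emph{extends} $\gamma$, and we write $\gamma e$ for the extended walk. In sums over such edges, $y$ always denotes the new end of $e$.

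Define formulas $F_\gamma$ recursively by
\[ F_{x_0}=F\,,\qquad F_{\gamma e}=(F_\gamma)_{x,e}\,. \]
The graph of $F_\gamma$ is obtained from $G$ by deleting all vertices of $\gamma$ except the last one, $x$. Its edges at $x$ are exactly the edges that extend $\gamma$. Let $\theta_\gamma=\theta(F_\gamma,x)$, and let $h_\gamma$ be the logarithm of the activity of $x$ in $F_\gamma$. Lemma~\ref{lemRecursion} reads
\begin{equation}\label{eqTree}
\theta_\gamma=h_\gamma+\sum_{e\text{ extends }\gamma}s_{e,x}\,g_e(s_{e,y}\theta_{\gamma e})\,.
\end{equation}

Each edge $f$ at $x$ in $G$ contributes at most once to the right-hand side of~\eqref{eqTree}. It may appear as a term of the sum, or it may contribute a factor in $\{1,b_f,1/b_f\}$ to the activity of $x$ in $F_\gamma$. Consequently
\begin{equation}\label{eqApriori}
|\theta_\gamma|\le\max_{v\in V}|\log\lambda_v|+\sum_{f\in E}\log(1/b_f)\,.
\end{equation}

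\subsection{Interval-valued tree recursions}

For an interval $I$ we write $|I|$ for its length. Sums of intervals and images of intervals under functions are taken pointwise.

Fix a depth $L\ge0$ and a number $M\ge1$ such that $|\theta_\gamma|\le M$ for every walk and every choice of the signs. For walks of length at most $L$, define intervals by
\begin{equation}\label{eqIntervals}
I_\gamma=\begin{cases}[-M,M]&\text{if }|\gamma|=L,\\[3pt]
\displaystyle h_\gamma+\sum_{e\text{ extends }\gamma}s_{e,x}\,g_e(s_{e,y}I_{\gamma e})&\text{if }|\gamma|<L.\end{cases}
\end{equation}

\begin{lemma}\label{lemIntervals}
For every walk $\gamma$, the formula $F_\gamma$ and the number $\theta_\gamma$ do not depend on the signs of the edges of $\gamma$. If $|\gamma|\le L$ then the same is true of $I_\gamma$, and $\theta_\gamma\in I_\gamma$. If $|\gamma|<L$ then
\begin{equation}\label{eqAdditive}
|I_\gamma|=\sum_{e\text{ extends }\gamma}|g_e(s_{e,y}I_{\gamma e})|\,.
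\end{equation}
\end{lemma}

\begin{proof}
The construction of $F_{\gamma e}$ from $F_\gamma$ deletes $e$ without using its signs. By induction on $|\gamma|$, the formula $F_\gamma$ does not depend on the signs of the edges of $\gamma$. Both $\theta_\gamma$ and $I_\gamma$ are determined by $F_\gamma$ together with the fixed data $\gamma$, $L$ and $M$, so they do not depend on these signs either.

The inclusion $\theta_\gamma\in I_\gamma$ follows from~\eqref{eqTree} by induction on $L-|\gamma|$. Identity~\eqref{eqAdditive} holds because the length of a sum of intervals is the sum of their lengths.
\end{proof}

\section{Contraction in expectation}\label{secContraction}

We keep the setting of Section~\ref{secTrees} and now assume that $F$ has random signs. All expectations in this section are over the signs. We begin with a single clause, which is where the weight~\eqref{eqWeight} arises.

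\begin{lemma}\label{lemOneStep}
For every edge $e$, every $t\in\R$ and every bounded interval $I$,
\[ \frac{|g_e'(t)|+|g_e'(-t)|}2\le w_e\qquad\text{and}\qquad\frac{|g_e(I)|+|g_e(-I)|}2\le w_e|I|\,. \]
\end{lemma}

\begin{proof}
Write $b=b_e$ and $z=e^t$. By~\eqref{eqGprime},
\[ |g_e'(t)|+|g_e'(-t)|=\frac z{z+b}+\frac1{1+bz}-1=\frac{1-b^2}{1+b^2+b(z+1/z)}\le\frac{1-b}{1+b}=2w_e\,, \]
where we used $z+1/z\ge2$. Since $g_e$ is monotone, integrating over $t\in I$ gives the second inequality.
\end{proof}

We now iterate this estimate. Write $\gamma'\succeq\gamma$ if $\gamma$ is an initial segment of $\gamma'$.

\begin{lemma}\label{lemManySteps}
For every walk $\gamma$ with $|\gamma|\le L$,
\[ w(\gamma)\,\E|I_\gamma|\le2M\sum_{\gamma'\succeq\gamma,\ |\gamma'|=L}w(\gamma')\,. \]
\end{lemma}

\begin{proof}
We use induction on $L-|\gamma|$. When $|\gamma|=L$ there is equality. Let $|\gamma|<L$ and let $e$ extend $\gamma$. Condition on all signs other than $s_{e,y}$. By Lemma~\ref{lemIntervals} this determines $I_{\gamma e}$, while $s_{e,y}$ is still uniform. Lemma~\ref{lemOneStep} then gives
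\[ \E|g_e(s_{e,y}I_{\gamma e})|\le w_e\,\E|I_{\gamma e}|\,. \]
Summing over $e$ and using~\eqref{eqAdditive}, we get
\[ w(\gamma)\,\E|I_\gamma|\le\sum_{e\text{ extends }\gamma}w(\gamma e)\,\E|I_{\gamma e}|\,, \]
and the inductive hypothesis applies to each term.
\end{proof}

The sign $s_{e,y}$ may well affect the intervals of the other children of $\gamma$. This does no harm, because each term of~\eqref{eqAdditive} is averaged separately.

For the sampler we need to weight each interval by the influence along the walk that leads to it. For $\gamma=(x_0,e_1,\dots,e_k,x_k)$, with initial segments $\gamma_i$ of length $i$, define
\begin{equation}\label{eqPi}
\pi(\gamma)=\prod_{i=1}^kq_i\,,\qquad q_i=\big|g_{e_i}'(s_{e_i,x_i}\theta_{\gamma_i})\big|\,.
\end{equation}
In particular $\pi(x_0)=1$.

\begin{lemma}\label{lemPath}
Let $X\ge0$ be a function of the signs that does not depend on the signs of the edges of $\gamma$. Then $\E[\pi(\gamma)X]\le w(\gamma)\,\E X$.
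\end{lemma}

\begin{proof}
Fix $1\le i\le k$. By Lemma~\ref{lemIntervals}, none of $\theta_{\gamma_i}$, $q_{i+1},\dots,q_k$ and $X$ depends on $s_{e_i,x_i}$. Averaging over this sign and applying Lemma~\ref{lemOneStep} gives
\[ \E[q_iq_{i+1}\cdots q_kX]\le w_{e_i}\,\E[q_{i+1}\cdots q_kX]\,. \]
Apply this for $i=1,\dots,k$ in turn.
\end{proof}

The following estimate controls the errors of both algorithms.

\begin{prop}\label{propContraction}
With both sums taken over walks from $x_0$,
\[ \E\sum_{|\gamma|\le L}\pi(\gamma)|I_\gamma|\le2M(L+1)\sum_{|\gamma|=L}w(\gamma)\,. \]
\end{prop}

\begin{proof}
By Lemma~\ref{lemIntervals} we may take $X=|I_\gamma|$ in Lemma~\ref{lemPath}. Together with Lemma~\ref{lemManySteps} this gives
\[ \E\big[\pi(\gamma)|I_\gamma|\big]\le2M\sum_{\gamma'\succeq\gamma,\ |\gamma'|=L}w(\gamma')\,. \]
Now sum over $\gamma$, noting that a walk of length $L$ has $L+1$ initial segments.
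\end{proof}

\section{Counting and sampling}\label{secAlgorithms}

In this section we prove Theorems~\ref{thmGeneral} and~\ref{thmInfluence}. By decreasing $\eps$ by a factor of at most $2$, we may assume that $\eps=2^{-j}$ for an integer $j\ge1$.

\subsection{Choice of depth}

Let $F$ have size $B$. Let $F'$ be the soft formula obtained by replacing every zero penalty with $2^{-3B-j-2}$, as in Lemma~\ref{lemSoften}. We define $F'$ for every choice of signs, whether or not $Z(F)>0$, so that we never condition on satisfiability.

Enumerate the variables as $v_1,\dots,v_n$. Let $F^{(i)}$ be the soft formula on $\{v_i,\dots,v_n\}$ obtained from $F'$ by setting $v_1,\dots,v_{i-1}$ to $+$. That is, we delete these variables, and for each edge $e$ from a deleted variable to a remaining variable $y$ we multiply the activity of $y$ by $\Psi_e(+,+)/\Psi_e(+,-)$. The Gibbs measure of $F^{(i)}$ is the conditional law of the remaining variables under $\mu_{F'}$.

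We apply Section~\ref{secTrees} to $F^{(i)}$ with root $v_i$, and mark the resulting quantities with a superscript $(i)$. By~\eqref{eqApriori}, and because the edges absorbed into the activities are no longer edges of $F^{(i)}$, we may use the same value
\[ M=\big(B+m(3B+j+2)\big)\log2 \]
for all $i$. Note that $e^M$ is an integer and that $1\le M\le7B^2j$. For a depth $L$, put
\begin{equation}\label{eqY}
Y_{j,L}=\sum_{i=1}^n\ \sum_{|\gamma|\le L}\pi^{(i)}(\gamma)\,|I^{(i)}_\gamma|\,,
\end{equation}
where the inner sum is over walks from $v_i$ in the graph of $F^{(i)}$.

\begin{lemma}\label{lemGood}
Suppose that $F$ has random signs and is $(A,\rho,D)$-sparse with $\rho<1$. Let
\[ L_j=\min\left\{n,\ \left\lceil\frac1{1-\rho}\log\frac{32MnA\,4^j}{\delta}\right\rceil\right\}\,. \]
Then with probability at least $1-\delta$ we have $Y_{j,L_j}\le2^{-j}/8$ for all $j\ge1$.
\end{lemma}

\begin{proof}
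Fix $j$ and write $L=L_j$. The activities of $F^{(i)}$ depend only on the signs of edges that meet $\{v_1,\dots,v_{i-1}\}$. Conditionally on those signs, $F^{(i)}$ has random signs, and Proposition~\ref{propContraction} applies to it. A walk from $v_i$ in $F^{(i)}$ is a walk from $v_i$ in $G$, and softening has not increased its weight. Summing over $i$ gives
\[ \E Y_{j,L}\le2M(L+1)S_L\le4MnS_L\,. \]
If $L=n$ then $S_L=0$. Otherwise $S_L\le Ae^{-(1-\rho)L}\le\delta4^{-j}/(32Mn)$. In either case $\E Y_{j,L}\le\delta4^{-j}/8$. By Markov's inequality the bound for $j$ fails with probability at most $\delta2^{-j}$, and we sum over $j$.
\end{proof}

\begin{lemma}\label{lemCost}
Suppose that $F$ is $(A,\rho,D)$-sparse with $\rho<1$. For any signs, the exponentials of the endpoints of all the intervals $I^{(i)}_\gamma$, for all depths $L\le L_j$, are rational and can be computed exactly in time~\eqref{eqTime}.
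\end{lemma}

\begin{proof}
At depth $L$ the $n$ trees have at most $\sum_{k\le L}N_k\le AD^{L+1}$ nodes in total. Since each $g_e$ is monotone, an endpoint of $I_\gamma$ is obtained by substituting one endpoint of each $I_{\gamma e}$ into~\eqref{eqIntervals}. After exponentiation, the result is an activity multiplied by one fractional linear function of each child's value. All coefficients are rationals with $\operatorname{poly}(B,j)$ bits, and so are the values $e^{\pm M}$ at depth $L$.

The bit length at a node is thus at most the sum of the bit lengths at its children plus $\operatorname{poly}(B,j)$. All bit lengths, and the total time, are therefore polynomial in $B$, $j$ and $AD^{L_j+1}$. Finally, $L_j=O\big(\log(AB/(\eps\delta))/(1-\rho)\big)$.
\end{proof}

\subsection{Counting}

\begin{proof}[Proof of Theorem~\ref{thmGeneral}, counting]
We have $Z(F)>0$ if and only if the clauses with penalty $0$ can be satisfied simultaneously. This can be tested in linear time~\cite{APT}. If $Z(F)=0$ we output $0$.

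Otherwise let $\sigma^+$ be the assignment with all values $+$. The chain rule for $\mu_{F'}(\sigma^+)$ gives
\[ Z(F')=\wt_{F'}(\sigma^+)\prod_{i=1}^n\Big(1+\exp\big(-\theta^{(i)}_{v_i}\big)\Big)\,. \]
Replacing each $\theta^{(i)}_{v_i}$ by the right or the left endpoint of $I^{(i)}_{v_i}$ gives rational numbers
\[ Z^-_L\le Z(F')\le Z_L^+\,. \]
The algorithm computes these for $L=1,2,\dots$ until $Z_L^+\le(1+\eps/4)Z_L^-$, and then outputs $Z_L^+$. It stops by $L=n$, since at that depth every interval is a single point. By Lemma~\ref{lemSoften}, on every input the output satisfies
\[ Z(F)\le Z_L^+\le(1+\eps/4)^2Z(F)\le(1+\eps)Z(F)\,. \]

It remains to bound the running time. The function $t\mapsto\log(1+e^{-t})$ is $1$-Lipschitz, so
\[ \log\frac{Z_L^+}{Z_L^-}\le\sum_{i=1}^n|I^{(i)}_{v_i}|\le Y_{j,L}\,. \]
Since $e^{\eps/8}\le1+\eps/4$, on the event of Lemma~\ref{lemGood} the algorithm stops by depth $L_j$. Lemma~\ref{lemCost} completes the proof.
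\end{proof}

\subsection{Flipping a variable}

We return to the setting of Section~\ref{secTrees}, with a soft formula whose signs are fixed. We describe an ideal procedure $\Flip(\gamma)$ that has access to the exact numbers $\theta_\gamma$. It acts on the current assignment $\sigma$ and changes only variables of $F_\gamma$.

Let $x$ be the end of $\gamma$ and let $a=\sigma_x$. The procedure goes through the edges $e$ that extend $\gamma$, in increasing order if $a=-$ and in decreasing order if $a=+$. For each such edge it puts $t=s_{e,y}\theta_{\gamma e}$ and
\begin{equation}\label{eqCoin}
(c,r)=\begin{cases}\big(-s_{e,y},\ b_e\,e^{g_e(t)}\big)&\text{if }a=s_{e,x},\\[2pt]
\big(s_{e,y},\ e^{-g_e(t)}\big)&\text{if }a\ne s_{e,x}.\end{cases}
\end{equation}
If $\sigma_y=c$ at that moment, it calls $\Flip(\gamma e)$ with probability $1-r$, using fresh randomness. After the last edge it sets $\sigma_x=-a$.

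We have $r\in(0,1]$ for every real $t$, because $0\le g_e\le\log(1/b_e)$. The procedure terminates because walks are self-avoiding, and each walk is called at most once.

\begin{lemma}\label{lemFlip}
Suppose that $\Flip(\gamma)$ is run on an assignment with law $\mu_{F_\gamma}(\,\cdot\mid\sigma_x=a)$. Then its output has law $\mu_{F_\gamma}(\,\cdot\mid\sigma_x=-a)$. If $\gamma=x_0$, then each walk $\gamma'$ is called with probability $\pi(\gamma')$.
\end{lemma}

\begin{proof}
We prove the first statement by induction on the number of variables of $F_\gamma$. Let $\nu_0,\dots,\nu_d$ be the measures~\eqref{eqNu} for $F_\gamma$ and $x$. The variables other than $x$ start with law $\nu_0$ if $a=-$ and with law $\nu_d$ if $a=+$. We show that each step moves their law one place along this sequence.

By~\eqref{eqTilt}, the step for the edge $e$ must turn $\nu$ into $\nu'$, where
\[ \nu\propto\Psi_e(a,\sigma_y)\,\mu_{F_{\gamma e}}\,,\qquad\nu'\propto\Psi_e(-a,\sigma_y)\,\mu_{F_{\gamma e}}\,. \]
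Both measures are mixtures of the same two laws $\mu_{F_{\gamma e}}(\,\cdot\mid\sigma_y=\pm)$. By~\eqref{eqNormalizer}, in both cases of~\eqref{eqCoin} we have
\[ \nu'(\sigma_y=c)=r\,\nu(\sigma_y=c)\,. \]
If the assignment has law $\nu$ before the step, then $\Flip(\gamma e)$ is called with probability
\[ (1-r)\,\nu(\sigma_y=c)=\nu(\sigma_y=c)-\nu'(\sigma_y=c)\,. \]
Given that it is called, its input has law $\mu_{F_{\gamma e}}(\,\cdot\mid\sigma_y=c)$. By induction its output has law $\mu_{F_{\gamma e}}(\,\cdot\mid\sigma_y=-c)$. The step therefore moves exactly the required mass from one component of the mixture to the other, and it produces $\nu'$. This proves the first statement.

Under $\nu$ and $\nu'$, the event $\sigma_y=s_{e,y}$ has probabilities $e^t/(e^t+1)$ and $e^t/(e^t+b_e)$ in some order. By~\eqref{eqGprime}, the probability of the call is thus $|g_e'(t)|$. We have also seen that, conditionally on a call being made, its input satisfies the hypothesis of the lemma. Multiplying these conditional probabilities along $\gamma'$ gives~\eqref{eqPi}.
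\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmInfluence}]
Give every clause of $\Phi$ the penalty $b\in(0,1)$. Let $W_x(b)$ be the least expected Hamming distance in a coupling of the resulting Gibbs measures conditioned on $\sigma_x=+$ and on $\sigma_x=-$. The input and output of $\Flip(x)$ form such a coupling, and each call itself changes one variable. By Lemma~\ref{lemFlip}, $W_x(b)\le\sum_\gamma\pi(\gamma)$, where the sum is over walks from $x$. Lemma~\ref{lemPath} with $X=1$, followed by Lemma~\ref{lemWalks}, gives
\[ \E W_x(b)\le\sum_{k\ge0}2^{-k}(2\alpha)^k=\frac1{1-\alpha}\,. \]
If $\Phi$ has solutions with both values of $x$, then as $b\to0$ the two conditioned measures converge to the uniform measures on those two sets of solutions, and so $W_x(b)\to W_x$. Otherwise $W_x=0$. The theorem follows from Fatou's lemma.
\end{proof}

\subsection{Sampling}

\begin{proof}[Proof of Theorem~\ref{thmGeneral}, sampling]
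We first describe an ideal sampler for $\mu_{F'}$. Start from $\sigma^+$. For $i=n,n-1,\dots,1$, with probability
\[ \mu_{F^{(i)}}(\sigma_{v_i}=-)=\frac1{1+\exp\big(\theta^{(i)}_{v_i}\big)} \]
run $\Flip(v_i)$ for the formula $F^{(i)}$.

Suppose that before stage $i$ the variables $v_{i+1},\dots,v_n$ have law $\mu_{F^{(i+1)}}$, which is vacuous for $i=n$. Since $\sigma_{v_i}$ is still $+$, the variables $v_i,\dots,v_n$ have law $\mu_{F^{(i)}}(\,\cdot\mid\sigma_{v_i}=+)$. By Lemma~\ref{lemFlip}, after stage $i$ they have law $\mu_{F^{(i)}}$. By induction the final assignment has law $\mu_{F'}$. Moreover, during stage $i$ a walk $\gamma$ is called with probability at most $\pi^{(i)}(\gamma)$.

The actual sampler computes the intervals at depth $L=L_j$ and makes two changes to the ideal one. It replaces each $\theta^{(i)}_\gamma$ by the left endpoint of $I^{(i)}_\gamma$, and it aborts if a walk of length $L$ is called. Couple the two samplers by using the same independent uniform random variable for corresponding coins. They agree unless one of the following occurs during the ideal run.
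\begin{itemize}
\item The initial coins of some stage $i$ disagree. This has probability at most $|I^{(i)}_{v_i}|$, since $t\mapsto1/(1+e^t)$ is $1$-Lipschitz.
\item In some stage $i$, a walk $\gamma$ with $|\gamma|<L$ is called and one of its coins disagrees. In~\eqref{eqCoin} we have $r\le1$, and $\log r$ differs from $\pm g_e(t)$ by a constant. The two values of $r$ for the edge $e$ therefore differ by at most $|g_e(s_{e,y}I^{(i)}_{\gamma e})|$. By~\eqref{eqAdditive}, this event has probability at most $\pi^{(i)}(\gamma)|I^{(i)}_\gamma|$.
\item In some stage $i$, a walk $\gamma$ with $|\gamma|=L$ is called. This has probability at most $\pi^{(i)}(\gamma)\le\pi^{(i)}(\gamma)|I^{(i)}_\gamma|$, since $|I^{(i)}_\gamma|=2M\ge1$.
\end{itemize}
Summing over $i$ and $\gamma$, the samplers disagree with probability at most $2Y_{j,L}$. On the event of Lemma~\ref{lemGood} this is at most $\eps/4$.

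There is at most one coin for each node of the $n$ trees, and all biases are rational. Rounding them to $O(\log(AD^{L+1}/\eps))$ binary digits changes the law of the output by at most $\eps/4$. Passing from $\mu_{F'}$ to $\mu_F$ costs a further $\eps/4$, by Lemma~\ref{lemSoften}.

Finally, if the sampler aborts or its output has weight zero in $F$, we return instead an assignment of positive weight found by the algorithm of~\cite{APT}. This does not increase the distance from $\mu_F$. The total error is less than $\eps$, and by Lemma~\ref{lemCost} the running time is~\eqref{eqTime}.
\end{proof}

\end{document}
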